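\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\ii}{{\rm i}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\begin{document}

\title{Standing oscillations of a capillary drop near the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

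\begin{abstract}
We prove that a three-dimensional drop of ideal fluid, driven only by its surface tension, has smooth, axisymmetric, time-periodic standing oscillations. They bifurcate from Rayleigh's modes of degree $2$ and $4$, for a set of amplitudes of density one at the origin. The problem is quasi-linear, has small divisors and an exact $1:3$ resonance, and contains no parameter. To our knowledge, no exact standing oscillation of a drop had been constructed before. The proof regularizes the linearized operator by means of the growing spectral gaps on the sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the free oscillations of a drop of incompressible, inviscid fluid in irrotational motion, without gravity. We normalize the density and the surface tension to $1$ and the volume to $4\pi/3$. The drop $\mathcal O_t\subset\R^3$ and the velocity potential $\Phi$ solve
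\[\label{CD}\tag{CD}
\begin{cases}
\Delta\Phi=0&\text{in }\mathcal O_t,\\
V_n=\pa_n\Phi,\qquad \pa_t\Phi+\frac12|\nabla\Phi|^2+\kappa=c(t)&\text{on }\pa\mathcal O_t.
\end{cases}
\]
Here $V_n$ is the normal velocity of the boundary, $\kappa$ is the sum of its principal curvatures, and $c(t)$ is a Bernoulli constant. We write $\mathcal O_t=\{rx: x\in\Sp,\ 0\le r<\varrho(t,x)\}$.

The unit ball is an equilibrium. In 1879 Rayleigh \cite{Ra} showed that the linearized problem has the standing waves $P_k(x_3)\cos(\Omega_kt)$, where $P_k$ is the Legendre polynomial and
\[
\Omega_k:=\sqrt{k(k-1)(k+2)}.
\]
The question is whether the nonlinear problem has such oscillations too. Since $\Omega_4=3\Omega_2$, the fundamental (prolate--oblate) mode is resonant with the mode of degree $4$. We prove the following.

\begin{theorem}\label{main}
There is a real algebraic number $\chi$ of degree three such that the following holds for $(A_2,A_4)=(1,\chi)$ and for $(A_2,A_4)=(0,1)$. There exist $\varpi\ne0$, $a_0,C>0$ and a Borel set $\mathcal G\subset(0,a_0]$ with
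\begin{equation}\label{meas}
{\rm meas}\big((0,\e]\setminus\mathcal G\big)\le C\e^2,\qquad 0<\e\le a_0,
\end{equation}
such that for every $a\in\mathcal G$ problem \eqref{CD} has a $C^\infty$ solution with these properties:

$\bullet$ it has period $2\pi/\om$ in time, where $\om=\Omega_2(1+\varpi a^2)$;

$\bullet$ it is invariant under the rotations about the $x_3$ axis and under $x\mapsto-x$;

$\bullet$ $\varrho$ is even in $t$ and $\Phi$ is odd in $t$;

$\bullet$ in every $C^r$ norm,
\[
\varrho(t,x)=1+a\big(A_2P_2(x_3)\cos\om t+A_4P_4(x_3)\cos3\om t\big)+O(a^2).
\]
\end{theorem}

One can take for $\chi$ any real root of the polynomial \eqref{cubic}. Since $\Phi$ vanishes at $t=0$, the theorem has a direct consequence for the Cauchy problem.

\begin{corollary}
Every $C^\infty$ neighborhood of the ball contains uncountably many non-spherical drops which, released from rest, stay smooth and strictly convex for all time and return periodically to rest in their initial shape.
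\end{corollary}

Nonlinear corrections to Rayleigh's modes were computed formally by Tsamopoulos and Brown \cite{TB}, and third order resonances were studied by Natarajan and Brown \cite{NB}. For the local Cauchy theory see \cite{BG}. Shao \cite{Sh} raised the existence of periodic solutions as a small divisor problem, and related its resonances to integer points on elliptic curves. The only small periodic solutions we know of are the rotating waves of Baldi, Julin and La Manna \cite{BJL} (see also \cite{BLL}). Their shape is constant in a rotating frame, and their construction meets no small divisors.

For two-dimensional fluids near a flat surface, standing waves were constructed in \cite{PT,IPT} and, with surface tension, by Alazard and Baldi \cite{AB}. Quasi-periodic ones were obtained in \cite{BM,BBHM}. The closest of these works to ours is \cite{AB}, where the surface tension coefficient is chosen so as to avoid resonances. Problem \eqref{CD} has no such parameter. Moreover, because of the poles, axial symmetry does not reduce it to an equation with smooth coefficients on the circle. We make no claim about the amplitudes outside $\mathcal G$, or about stability.

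\medskip\noindent
{\bf Scheme of the proof.} We use a Newton iteration with excision of parameters, in the tradition of \cite{CW}. There are three main ingredients:
\begin{itemize}
\item[1)] a regularization of the linearized operator;
\item[2)] the off-diagonal decay of its matrix in spherical harmonics;
\item[3)] the arithmetic of the frequencies $\Omega_k$.
\end{itemize}

The idea behind 1) comes from the work of Feola and Gr\'ebert \cite{FG} on the Schr\"odinger equation on the sphere. Dividing the off-diagonal blocks of a perturbation by growing spectral gaps makes it smoothing, and the smoothing then pays for the small divisors. Here $\Omega_{k+1}-\Omega_k\sim\frac32k^{1/2}$, while the perturbation has order $3/2$. We first lower this order to $1$ by parametrizing the meridians by arc length and symmetrizing, in the spirit of \cite{AB}. We then iterate the division by the gaps in its pseudo-differential form, which is that of \cite{We,BGMR,FGN}. On axisymmetric functions the resulting normal form is diagonal.

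In \cite{FG}, following \cite{BP}, the decay in 2) is obtained for multiplication operators from the product rule for spherical harmonics. Here it follows from rotation invariance. We use it to deduce tame estimates for the inverse of the linearized operator from a normal form that is controlled only in finitely many norms (Proposition \ref{inverse}). This is related to the use of off-diagonal decay in multiscale analysis, see for instance \cite{BB}. It spares us tame estimates on the normal form.

Concerning 3), we determine all the exact resonances with a theorem of Rickert \cite{Ri}. The non-degeneracy conditions are checked by following the powers of the prime $17$ in the Lindstedt series.

\section{Functional setting}

\subsection{Spaces of functions}
We write $\langle u\rangle$ for the mean of $u$ on $\Sp$, and use the scalar product $\langle uv\rangle$. From now on $\nabla,\dv,\Delta$ are those of $\Sp$. Let $\Pi_k$ be the projector on the space $E_k$ of spherical harmonics of degree $k$, and define $\Pi_{\le N}$, $\Pi_{>N}$ accordingly. Set $\D:=\sum_kk\Pi_k$, so that $-\Delta=\D^2+\D$. Negative powers of an operator are defined to be zero on its kernel.

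Let $H^s_0$ be the Sobolev space of real functions of zero mean, with norm $\|\D^su\|_{L^2}$. We call \emph{symmetries} the rotations about the $x_3$ axis and the map $x\mapsto-x$. The subspace $h^s\subset H^s_0$ of invariant functions has the orthogonal basis $P_k=P_k(x_3)$, $k=2,4,6,\dots$, and $\langle P_k^2\rangle=1/(2k+1)$. Its complexification is $h^s_\C$. With $\T=\R/2\pi\Z$, put
\[
\bar X^s:=H_0^{s+\frac14}\times H_0^{s-\frac14},\qquad X^s:=h^{s+\frac14}\times h^{s-\frac14},\qquad
\mathcal Z:=\bigcap_sC^\infty(\T;X^s).
\]
An integer $p$ will be fixed in Proposition \ref{regu}. We use the norms
\[
|z|_s:=\|z\|_{L^2(\T;X^s)},\qquad\|z\|_s:=\|z\|_{H^p(\T;X^s)},\qquad\|z\|'_s:=\|z\|_{H^{p-1}(\T;X^s)},
\]
and we use $|\cdot|_s$ also for functions with values in $h^s_\C$. The operator norm between spaces of indices $s$ and $s'$ is $\|\cdot\|_{s\to s'}$. A bar over a function denotes its time average, and $\pair{z}{z'}$ is the space-time mean of $z\cdot z'$.

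We split $z=z^++z^-$, where $z^+$ has its first component even in $t$ and its second odd, and $z^-$ has the opposite parities. This gives $\mathcal Z=\mathcal Z^+\oplus\mathcal Z^-$.

\subsection{Hamiltonian structure}
Put $q:=(\varrho^3-1)/3$, $\eta:=\log\varrho$ and $\psi(x):=\Phi(\varrho(x)x)$. The volume constraint is $\langle q\rangle=0$, and we normalize $\langle\psi\rangle=0$. Pulled back to $\Sp$, the surface has metric $g=e^{2\eta}(g_{\Sp}+d\eta^2)$ and area density $\mathtt j=e^{2\eta}\sqrt{1+|\nabla\eta|^2}$. Define
\[
G(q)\psi:=\mathtt j\,\pa_n\Phi,\qquad
\mathtt b:=r\pa_r\Phi|_{r=\varrho}=\frac{e^{-\eta}G(q)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2}.
\]
Then $G(0)=\D$, and the chain rule turns \eqref{CD} into
\begin{equation}\label{zak}
\pa_tq=G(q)\psi,\qquad
\pa_t\psi=-\Pi_{>0}\Big[\tfrac12e^{-2\eta}\big(|\nabla\psi|^2-(1+|\nabla\eta|^2)\mathtt b^2\big)+\kappa\Big].
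\end{equation}
This system is Hamiltonian (see \cite{BG,BJL}, or use \eqref{shape}). With $z=(q,\psi)$ it reads
\[
\pa_tz=\X(z):=J\nabla H(z),\qquad H=\tfrac12\langle\psi\,G(q)\psi\rangle+\langle\mathtt j\rangle,\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Let $H_j$ and $\X_j=J\nabla H_{j+1}$ be the Taylor terms of degree $j$. Expanding with \eqref{shape} gives
\begin{equation}\label{taylor}
\begin{aligned}
H_2&=\big\langle\tfrac12\psi\D\psi+\tfrac12|\nabla q|^2-q^2\big\rangle,\\
H_3&=\big\langle\tfrac12q\big(|\nabla\psi|^2-(\D\psi)^2\big)+\tfrac43q^3-2q|\nabla q|^2\big\rangle,\\
H_4&=\tfrac12\big\langle (q\D\psi)\,\D(q\D\psi)+q^2\big((\D\psi)^2-\D\psi\,\D^2\psi-|\nabla\psi|^2\big)\big\rangle\\
&\quad+\big\langle-\tfrac73q^4+7q^2|\nabla q|^2-\tfrac18|\nabla q|^4\big\rangle.
\end{aligned}
\end{equation}

By Lemma \ref{DN}, $\X$ is analytic from a ball of $\bar X^4$ to $\bar X^2$. It commutes with $SO(3)$. In particular each $\X_j$ maps finite sums of spherical harmonics to finite sums.

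\begin{lemma}\label{tame}
For $\|z\|_{X^4}$ small and integers $s\ge4$,
\begin{equation}\label{eq:tame}
\begin{aligned}
\|\X(z)\|_{X^{s-2}}&\le C_s\|z\|_{X^s},\\
\|\X'(z)w\|_{X^{s-2}}&\le C_s\big(\|w\|_{X^s}+\|z\|_{X^s}\|w\|_{X^4}\big),\\
\|\X''(z)[w,w']\|_{X^{s-2}}&\le C_s\big(\|w\|_{X^s}\|w'\|_{X^4}+\|w\|_{X^4}\|w'\|_{X^s}\\
&\qquad\quad+\|z\|_{X^s}\|w\|_{X^4}\|w'\|_{X^4}\big).
\end{aligned}
\end{equation}
The same holds with each $X^r$ replaced by $H^j(\T;X^r)$, for fixed $j\ge1$. Moreover, for integers $s\ge0$ and for $N\ge1$,
\begin{equation}\label{offdiag}
\|\Pi_{>2N}\X'(z)\Pi_{\le N}\|_{4\to19}\le C_sN^{-s}\|z\|_{X^{s+25}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma_1,\Gamma_2,\Gamma_3$ generate the rotations. The norm of $\bar X^{r+n}$ is equivalent to $\sum_{|\alpha|\le n}\|\Gamma^\alpha z\|_{\bar X^r}$, where $\Gamma^\alpha$ runs over the words in the $\Gamma_i$. Equivariance gives $\Gamma_i\X(z)=\X'(z)\Gamma_iz$. Hence $\Gamma^\alpha\X(z)$ is a sum of terms $\X^{(i)}(z)[\Gamma^{\alpha_1}z,\dots,\Gamma^{\alpha_i}z]$ with $\sum|\alpha_n|=|\alpha|$, and similarly for the derivatives of $\X$. Cauchy estimates in $\bar X^4$ and interpolation give \eqref{eq:tame}. The same proof applies in $H^j(\T;\bar X^r)$, because $H^j(\T)$ is an algebra.

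Let $\A=\X'(z)$ and ${\rm Cas}:=-\sum_i{\rm ad}_{\Gamma_i}^2$. Since $[\Gamma_i,\A]=\X''(z)[\Gamma_iz,\cdot]$, the same argument gives $\|{\rm Cas}^j\A\|_{4\to2}\le C_j\|z\|_{X^{4+2j}}$ for $j\ge1$. On ${\rm Hom}(E_{k'},E_k)$, with the Hilbert--Schmidt norm, ${\rm Cas}$ is self-adjoint. By the Clebsch--Gordan rule its eigenvalues are $n(n+1)$ with $n\ge|k-k'|$. Therefore
\[
\|\Pi_k\A\Pi_{k'}\|_{4\to2}\le C_j(k')^{1/2}|k-k'|^{-2j}\|z\|_{X^{4+2j}},\qquad k\ne k'.
\]
Multiply by $k^{17}$, take $2j\in\{s+20,s+21\}$, and sum over $k'\le N$ and $k>2N$.
\end{proof}

\subsection{Linear operators}\label{linop}
Smooth maps between Fr\'echet spaces are understood as in \cite{Ha}: all iterated directional derivatives exist and are jointly continuous. Consider a smooth map defined near a point of $\mathcal Z\times\R$, and a continuous seminorm on its target. By continuity, its first three derivatives are bounded in that seminorm, on some neighborhood, with respect to a single norm $H^p(\T;X^p)\times\R$. We never need the value of $p$.

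Let $\Psi^r$ be the Fr\'echet space of pseudo-differential operators on $\Sp$ of order $r$ and type $(1,0)$. We use the following standard facts (see \cite{Ta,We,BGMR}).
\begin{itemize}
\item[(P1)] Adjoints, products and the action on Sobolev spaces are continuous. The commutator of scalar operators is continuous from $\Psi^r\times\Psi^{r'}$ to $\Psi^{r+r'-1}$. Conjugation by a diffeomorphism is smooth in both arguments.
\item[(P2)] If $f$ is a classical symbol of order $r$ on $\R$, then $f(\D)\in\Psi^r$ is classical. The map $(\tau,W)\mapsto e^{\ii\tau\D}We^{-\ii\tau\D}$ is smooth from $\T\times\Psi^r$ to $\Psi^r$ (Egorov's theorem).
\item[(P3)] Let $S$ be a matrix with entries in $\Psi^0$, or a skew-adjoint scalar operator in $\Psi^{1/2}$. Then $e^{\tau S}$, $|\tau|\le1$, is bounded on each Sobolev space, with a bound that depends on finitely many seminorms of $S$.
\end{itemize}
A $2\times2$ matrix $W$ of real operators is \emph{Hamiltonian} if $JW$ is symmetric. Its skew-symmetric part then commutes with $J$ and its symmetric part anticommutes with $J$. Both parts are Hamiltonian.

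\section{A bifurcation theorem and its application to (CD)}

\subsection{The bifurcation theorem}
Let $\om_*:=\Omega_2=\sqrt8$ and $L_*:=\om_*\pa_t-\X'(0)$. Let $\Lambda$ act on $E_k$ as $\Omega_k$. Let $\Theta$ act on $E_k$ as $(k/\Omega_k)^{1/2}$ for $k\ge2$, and as $1$ for $k\le1$. We identify a pair $(v_1,v_2)$ with $v_1-\ii v_2$, so that $J$ becomes multiplication by $\ii$. The isomorphism $T_0:={\rm diag}(\Theta,\Theta^{-1}):h^s_\C\to X^s$ satisfies
\begin{equation}\label{T0}
T_0^{-1}L_*T_0=\om_*\pa_t-\ii\Lambda.
\end{equation}
By Lemma \ref{arith}, the kernel of $L_*$ is $\K=T_0(\C e^{\ii t}P_2\oplus\C e^{3\ii t}P_4)$. We have $\K=\K^+\oplus\K^-$ with $\K^\pm\subset\mathcal Z^\pm$ and $\K^-=\pa_t\K^+$. A basis of $\K^+$ is
\[
e_2=P_2\big(\cos t,-\tfrac12\om_*\sin t\big),\qquad e_4=P_4\big(\cos3t,-\tfrac34\om_*\sin3t\big).
\]
Let $\Pi_\K$ be the projector on $\K$ that corresponds, through $T_0$, to the orthogonal one. Let $\mathcal T\subset\mathcal Z$ be the space of finite Fourier--Legendre sums. By \eqref{T0}, $L_*$ is bijective on $\mathcal T\cap\ker\Pi_\K$.

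For $y\in\K^+$, the function $\X_2(y)$ has only even harmonics in time, so $\Pi_\K\X_2(y)=0$. We can thus define
\[
w_2(y):=L_*^{-1}\X_2(y),\qquad I(y):=\overline{H_2(y)},\qquad Q(y):=\overline{H_4(y)}+\tfrac12\pair{\nabla H_3(y)}{w_2(y)}.
\]
Finally, let $\vartheta$ be the colatitude, and let $\pi\ell(q)$ be the length of a meridian of the drop:
\[
\ell(q):=\frac1\pi\int_0^\pi e^\eta\sqrt{1+(\pa_\vartheta\eta)^2}\,d\vartheta,\qquad m(z):=\ell(q)^{-3/2}.
\]
We define $m_2(y)$ by $\overline m(ay+a^2w_2(y))=1+m_2(y)a^2+O(a^3)$.

\begin{theorem}\label{abstract}
Let $\varpi\in\R$, and let $y_0\in\K^+$ be a non-degenerate critical point of $\varpi I-Q$ such that $m_2(y_0)\ne\varpi$. Put $\om(a):=\om_*(1+\varpi a^2)$. There is a Borel set $\mathcal G$ satisfying \eqref{meas} such that, for $a\in\mathcal G$, the equation
\[
F_a(z):=\om(a)\pa_tz-\X(z)=0
\]
has a solution $z\in\mathcal Z^+$ with $z=ay_0+O(a^2)$ in every $C^r$ norm.
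\end{theorem}

The proof occupies Sections \ref{sec:regu} and \ref{sec:iter}.

\subsection{Application to (CD)}
For $y=A_2e_2+A_4e_4$ we have
\[
I=\tfrac25A_2^2+A_4^2,\qquad Q=Q_0A_2^4+Q_1A_2^3A_4+Q_2A_2^2A_4^2+Q_4A_4^4,
\]
and $m_2=m'A_2^2+m''A_4^2$. The other monomials vanish on averaging in time. Let $\nu$ be the $17$-adic valuation on $\mathbb Q$.

\begin{lemma}\label{coeff}
These coefficients are rational, and
\[
\nu(Q_0),\,\nu(Q_2),\,\nu(m'),\,\nu(m'')\ge0,\qquad\nu(Q_4)=-2,\qquad Q_1=\tfrac3{308}.
\]
\end{lemma}

\begin{proof}
By \eqref{taylor}, the components of $\nabla H_3$ are
\[
\begin{aligned}
\nabla_qH_3&=\Pi_{>0}\big(\tfrac12|\nabla\psi|^2-\tfrac12(\D\psi)^2+4q^2+2|\nabla q|^2+4q\Delta q\big),\\
\nabla_\psi H_3&=-\dv(q\nabla\psi)-\D(q\D\psi).
\end{aligned}
\]
Put $\lambda_k=k(k+1)$. We use the rule $\Pi_k(\nabla P_i\cdot\nabla P_j)=\frac12(\lambda_i+\lambda_j-\lambda_k)\Pi_k(P_iP_j)$.

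Thus $\nabla H_3(y)$ is a sum of terms $P_k(\alpha\cos lt,\om_*\beta\sin lt)$, with $\beta=0$ if $l=0$. Each of them produces in $w_2(y)$ the term $P_k(\mathtt x\cos lt,\om_*\mathtt y\sin lt)$, where
\begin{equation}\label{xy}
\mathtt x=\frac{8l\beta-k\alpha}{\Omega_k^2-8l^2},\qquad\mathtt y=-\frac{l\mathtt x+\beta}{k}.
\end{equation}
The divisors $\Omega_k^2-8l^2$ that occur are
\[
\begin{array}{c|rrrr}
&k=2&k=4&k=6&k=8\\\hline
l=0&8&72&240&560\\
l=2&-24&40&208&\\
l=4&-120&-56&112&\\
l=6&-280&-216&-48&272
\end{array}
\]
Only $272=16\cdot17$ is divisible by $17$. The number $\om_*$ enters $Q$ only through $\om_*^2=8$, so all the coefficients are rational.

\smallskip\noindent\emph{Valuations.} For $k\le8$, the coefficients of $P_k$ have $\nu\ge0$ and the leading one has $\nu=0$. So, on polynomials in $x_3$ of degree at most $8$, the operators $\Pi_k$ and $\D$ introduce no factor $17$ in denominators. Also $\langle x_3^{2j}\rangle=1/(2j+1)$.

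The coefficients $Q_0,Q_2$ are means of polynomials of degree at most $12$, and they do not involve the divisor $272$. Hence $\nu(Q_0),\nu(Q_2)\ge0$. Next,
\[
\ell(q)=\frac1\pi\int_0^\pi\big(1+q-q^2+\tfrac12(\pa_\vartheta q)^2\big)d\vartheta+O(q^3).
\]
The numbers $\frac1\pi\int_0^\pi\cos^j\vartheta\,d\vartheta$ are dyadic rationals, and only the terms of $w_2$ with $l=0$ contribute to $m_2$. Hence $\nu(m'),\nu(m'')\ge0$.

In $Q_4$ the polynomials have degree at most $16$. So every contribution has $\nu\ge-1$, except possibly that of $(k,l)=(8,6)$. The coefficient of $P_8$ in $P_4^2$ is $c=490/1287$. For this term of $\nabla H_3(e_4)$ we find
\[
(\alpha,\beta)=c\,(-18,-\tfrac32),\qquad(\mathtt x,\mathtt y)=c\,(\tfrac9{34},-\tfrac3{272}).
\]
Its contribution to $Q_4$ is
\[
\frac{\alpha\mathtt x+8\beta\mathtt y}{4\cdot17}=-\frac{315\,c^2}{16\cdot17^2}.
\]
Hence $\nu(Q_4)=-2$.

\smallskip\noindent\emph{The resonant coefficient.} Since $JL_*$ is symmetric,
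\[
Q_1=\pair{d\nabla H_3(e_2)e_4}{w_2(e_2)}+\overline{dH_4(e_2)e_4}.
\]
Write
\[
P_2^2=\sum c_kP_k=\tfrac15+\tfrac27P_2+\tfrac{18}{35}P_4,\qquad P_2P_4=\sum c'_kP_k=\tfrac27P_2+\tfrac{20}{77}P_4+\tfrac5{11}P_6.
\]
Every term of $Q_1$ is a sum over $k=2,4$ with the weights $c_kc'_k/(2k+1)$, which equal $4/245$ and $8/539$. In the first term only $l=2$ contributes. Denote by $c_k(\alpha,\beta)$ and $c'_k(\alpha',\beta')$ the coefficients of index $(k,2)$ of $\nabla H_3(e_2)$ and of $d\nabla H_3(e_2)e_4$. Put $\gamma=6-\lambda_k/2$ and $\gamma'=13-\lambda_k/2$. Then
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|cc}
&k=2&k=4\\\hline
(\alpha,\beta)&(-\frac{13}2,\frac14)&(-10,-\frac12)\\
(\mathtt x,\mathtt y)\text{ from }\eqref{xy}&(-\frac{17}{24},\frac7{12})&(\frac45,-\frac{11}{40})\\
(\alpha',\beta')&(-25,-\frac{11}4)&(-\frac{99}2,-\frac{13}8)\\\hline
\frac12(\alpha'\mathtt x+8\beta'\mathtt y)&\frac{39}{16}&-\frac{1441}{80}\\
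-\frac14(4k-4-\gamma)+\frac38(8k-16-\gamma')&-4&\frac78\\
\frac18\big(-\frac{28}3+14(\gamma+\gamma')-\frac12\gamma\gamma'\big)&\frac{473}{24}&-\frac{13}6
\end{array}
\]
The last three rows are the contributions of $H_3$, of the first line of $H_4$, and of the second line of $H_4$. Adding them,
\[
Q_1=\frac4{245}\cdot\frac{871}{48}-\frac8{539}\cdot\frac{4633}{240}=\frac3{308}.\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
We check the hypotheses of Theorem \ref{abstract}. The point $(1,\chi)$ is critical for $\varpi I-Q$ if and only if
\[
\varpi=5Q_0+\tfrac{15}4Q_1\chi+\tfrac52Q_2\chi^2
\]
and $\chi$ is a root of
\begin{equation}\label{cubic}
\mathtt C(\chi):=(4Q_4-5Q_2)\chi^3-\tfrac{15}2Q_1\chi^2+(2Q_2-10Q_0)\chi+Q_1.
\end{equation}
This cubic has no rational root. Indeed, if $\nu(\chi)\le0$, the first term has strictly smaller valuation than the others. If $\nu(\chi)\ge1$, the last term does. So $\mathtt C$ is irreducible, and any real root $\chi$ is simple and has degree three.

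Both $\varpi$ and $\varpi-m_2$ are rational polynomials in $\chi$ of degree at most two, with nonzero linear term. Hence neither vanishes.

Let $(U_2,U_4)$ be the gradient of $\varpi I-Q$. In the coordinates $A_2$ and $\chi=A_4/A_2$ we have $U_4-\frac52\chi U_2=-A_2^3\mathtt C(\chi)$. At the critical point, the Jacobian of $(U_2,U_4-\frac52\chi U_2)$ is therefore triangular, with diagonal entries $-\frac85\varpi$ and $-\mathtt C'(\chi)$. The critical point is non-degenerate.

The point $(0,1)$ is critical for $\varpi=2Q_4$. The Hessian there is ${\rm diag}(\frac85Q_4-2Q_2,-8Q_4)$, and $\varpi-m_2=2Q_4-m''$. These numbers have valuation $-2$, so none is zero.

In both cases $z(\om(a)t)$ solves \eqref{zak}, and $\varrho=1+q+O(q^2)$.
\end{proof}

\section{The regularization step}\label{sec:regu}

We now diagonalize the linearized operator, up to a smoothing remainder, at any small $z\in\mathcal Z$.

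\begin{proposition}\label{regu}
There are an integer $p\ge21$ and constants $\delta>0$, $C,K\ge1$ with the following property. If $z\in\mathcal Z$ and $\|z\|_p+|\om-\om_*|\le\delta$, there are real-linear isomorphisms $T(t):h^s_\C\to X^s$, real functions $\mu_k(t)$ and operators $R(t)$, all $2\pi$-periodic, such that
\begin{equation}\label{conj}
\big(\om\pa_t-\X'(z)\big)T=T\big(\om\pa_t-\ii\,{\rm diag}_k\,\mu_k(t)-R(t)\big).
\end{equation}
Uniformly in $t$:

\noindent{\rm(i)} $\|T^{\pm1}\|_{s\to s}\le C$ for $-1\le s\le21$, and
\begin{equation}\label{local}
\|\Pi_{>KN}T^{\pm1}\Pi_{\le N}\|_{0\to20}\le CN^{-1},\qquad N\ge1;
\end{equation}
{\rm(ii)} the quantities $\|R\|_{0\to20}$, $\|T-T_0\|_{0\to-1}$, $\|T^{-1}-T_0^{-1}\|_{21\to20}$ and $|\mu_k(t)/\Omega_k-1|$ are at most $C\|z\|_p$;

\noindent{\rm(iii)} $\bar\mu_k(z,\om)$ is invariant under time translations of $z$. The derivatives of order at most $3$ of $\bar\mu_k/\Omega_k-\overline m$, for the norm $\|z\|_p+|\om|$, are bounded by $Ck^{-1/2}$. Those of $\overline m$ are bounded by $C$.
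\end{proposition}

\begin{proof}
All the operators below act on functions of zero mean and commute with the symmetries. By $W\in\Psi^r$ we mean that $(z,\om)\mapsto W$ is a smooth map into $C^\infty(\T;\Psi^r)$, defined near $(0,\om_*)$. Every construction commutes with time translations. Each uses finitely many operations from (P1)--(P2) and time derivatives, so this smoothness is preserved.

\smallskip\noindent
{\bf Step 1: the highest order.} By \eqref{zak} and Lemma \ref{DN},
\[
\X'(z)=J\begin{pmatrix}H_{qq}&H_{q\psi}\\H_{q\psi}^*&G(q)\end{pmatrix},\qquad H_{q\psi}\in\Psi^1.
\]
A variation $\hat q$ moves the surface by $\hat q/\mathtt j$ in the normal direction, and only $\kappa$ contributes to $H_{qq}$ at order $2$. So $H_{qq}\in\Psi^2$ and $G(q)\in\Psi^1$ are classical, with principal symbols $|\xi|_g^2/\mathtt j$ and $\mathtt j|\xi|_g$.

Let $\varphi$ be the diffeomorphism of $\Sp$ that preserves the longitude $\phi$ and whose inverse is
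\[
\vartheta\mapsto\ell^{-1}\int_0^\vartheta e^\eta\sqrt{1+(\pa_\vartheta\eta)^2}.
\]
This function is the sum of $\vartheta$ and a smooth, odd, $\pi$-periodic function. Hence $\varphi$ is smooth at the poles and commutes with the symmetries. We have $g':=\varphi^*g=\ell^2(d\vartheta^2+f(\vartheta)^2d\phi^2)$, where $f$ is odd at each pole and has slope $\pm1$ there. So $c:=f^{-2}-\sin^{-2}\vartheta$ is a smooth function on $\Sp$. It depends smoothly on $q$, vanishes for $q=0$, and
\[
|\xi|_{g'}^2=\ell^{-2}\big(|\xi|^2+c\,\xi_\phi^2\big),
\]
where $\xi_\phi$ is the symbol of $-\ii\pa_\phi$.

Let $\mathtt j'$ be the area density of $g'$. Define
\[
\mathcal C(\hat q,\hat\psi):=\big({\rm Jac}(\varphi)\,\hat q\circ\varphi,\ \Pi_{>0}(\hat\psi\circ\varphi)\big),\qquad
M:=\Pi_{>0}(\mathtt j')^{1/2}\ell^{1/4}\Pi_{>0},
\]
\[
T_1:=\mathcal C^{-1}{\rm diag}(M\Theta,M^{-1}\Theta^{-1}).
\]
Here $M^{-1}$, the inverse on functions of zero mean, is a multiplication operator plus a smooth operator of finite rank. The map $T_1$ is symplectic, and $T_1^{-1}\pa_tT_1\in\Psi^1$. It conjugates $\om\pa_t-\X'(z)$ to $\om\pa_t-JB$, with $B$ symmetric. The off-diagonal entries of $B$ are in $\Psi^1$. Its diagonal entries have the principal symbols
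\[
m\big(|\xi|^2+c\,\xi_\phi^2\big)|\xi|^{-1/2},\qquad m\big(|\xi|^2+c\,\xi_\phi^2\big)^{1/2}|\xi|^{1/2}.
\]

Each of these equals $m|\xi|^{3/2}+b\,\xi_\phi^2$, where $b$ is smooth, invariant, even in $\xi$, homogeneous of degree $-1/2$, and zero for $q=0$. Let ${\rm Op}$ be a real, symmetric, invariant quantization. We add $\pa_\phi{\rm Op}(b)\pa_\phi$ to the corresponding entry, which does not change its action on $h^s$. On invariant functions we thus obtain
\begin{equation}\label{step1}
\om\pa_t-\A,\qquad\A=m(t)J\Lambda+W,
\end{equation}
where $W\in\Psi^1$ is Hamiltonian and vanishes for $z=0$.

The next two steps use the formula
\begin{equation}\label{lie}
e^{-S}(\om\pa_t-\A)e^S=\om\pa_t-e^{-S}\A e^S+\om\int_0^1e^{-\tau S}(\pa_tS)e^{\tau S}d\tau.
\end{equation}
In both steps $S$ is Hamiltonian and vanishes for $z=0$, and each commutator with $S$ lowers the order by at least $1/2$. By Taylor's formula, the new matrix is
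\[
\A+[\A,S]-\om\pa_tS+\tfrac12[[\A,S],S]+\dots,
\]
a finite sum of Hamiltonian commutators, plus integrals of terms $e^{-\tau S}W'e^{\tau S}$. Here $W'\in\Psi^{-20}$ vanishes for $z=0$. We put these integrals in the remainder. In later steps the remainder is merely conjugated by the new flows.

\smallskip\noindent
{\bf Step 2: the symmetric part.} Suppose that the symmetric part $W^{\rm s}$ of $W$ is in $\Psi^r$, with $r\le1$. Take
\[
S:=\frac1{2m}\Lambda^{-1/2}JW^{\rm s}\Lambda^{-1/2}\in\Psi^{r-3/2}.
\]
This matrix is Hamiltonian and anticommutes with $J$. So
\[
[mJ\Lambda,S]=mJ(\Lambda S+S\Lambda)=-W^{\rm s}\mod\Psi^{r-1}.
\]
All the other new terms are in $\Psi^{r-1/2}$. The new matrix therefore has the form \eqref{step1} with $W^{\rm s}\in\Psi^{r-1/2}$. After finitely many repetitions $W^{\rm s}\in\Psi^{-20}$, and we put it in the remainder.

\smallskip\noindent
{\bf Step 3: division by the gaps.} Now $\A$ commutes with $J$, so it is a scalar operator on complex functions. Suppose that
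\[
\A=\ii(m\Lambda+Z+V),\qquad Z\in\Psi^1,\quad[Z,\D]=0,\quad V\in\Psi^r,\quad r\le1,
\]
where $Z,V$ are self-adjoint and vanish for $z=0$. Initially $Z=0$ and $r=1$. With $V(\tau)=e^{\ii\tau\D}Ve^{-\ii\tau\D}$, put
\[
V^{\rm d}:=\frac1{2\pi}\int_0^{2\pi}V(\tau)d\tau,\qquad Y:=\frac1{2\pi}\int_0^{2\pi}(\pi-\tau)V(\tau)d\tau.
\]
Both are self-adjoint and belong to $\Psi^r$. The operator $V^{\rm d}$ is the block-diagonal part of $V$. The off-diagonal blocks of $Y$ are $\ii\Pi_kV\Pi_{k'}/(k-k')$, so $[\D,Y]=\ii(V-V^{\rm d})$. Take
\[
S:=\frac{2\ii}{3m}\D^{-1/4}Y\D^{-1/4}\in\Psi^{r-1/2}.
\]
The principal symbols of $\Lambda$ and $\D$ are $|\xi|^{3/2}$ and $|\xi|$. Hence, modulo $\Psi^{r-1}$,
\[
[\ii m\Lambda,S]=\tfrac32\ii m\,\D^{1/2}[\D,S]=-\ii(V-V^{\rm d}).
\]
The terms $[Z+V,S]$, $\pa_tS$ and the higher commutators are in $\Psi^{r-1/2}$. So we recover the same form, with $Z+V^{\rm d}$ in place of $Z$ and $r-1/2$ in place of $r$. After finitely many repetitions $V\in\Psi^{-20}$, and we put it in the remainder.

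The final $Z$ commutes with $\D$ and with the rotations about the axis. Hence $ZP_k=\zeta_k(t)P_k$ with $\zeta_k$ real, and $|\zeta_k|/k$ is bounded by a seminorm of $Z$. This gives \eqref{conj}, where $\mu_k=m\Omega_k+\zeta_k$ and $T$ is the product of $T_1$ and the flows.

\smallskip\noindent
{\bf Step 4: estimates.} Only finitely many seminorms are involved in what follows, so we can fix $p$ and $\delta$ as in Section \ref{linop}. Item (iii), the boundedness of $T^{\pm1}$, and the bounds on $R$ and $\mu_k$ follow from smoothness and (P3). The bounds on $T^{\pm1}-T_0^{\pm1}$ hold because $e^S-{\rm Id}$ and $u\mapsto u\circ\varphi^{\pm1}-u$ are $O(\|z\|_p)$ with a loss of at most one derivative.

Property \eqref{local} is stable under products of bounded operators, the constants $K$ being multiplied. So it suffices to check it for each factor. Duhamel's formula and (P3) show that ${\rm ad}_\D^j(e^{\pm S})$ loses at most $j/2$ derivatives. Hence $\|\Pi_ke^{\pm S}\Pi_{k'}\|\le C_jk^{-j/2}$ for $k\ge2k'$. The same holds for $M^{\pm1}$ and for multiplication operators, while $\Theta$ is diagonal.

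It remains to treat composition with $\varphi^{\pm1}$. An invariant function $u=\Pi_{\le N}u$ is a cosine polynomial in $\vartheta$ of degree at most $N$, with coefficients $O(N\|u\|_{L^2})$. We may assume $|\pa_\vartheta\varphi^{\pm1}|\le3/2$. By non-stationary phase, for $n\le N$ the Fourier coefficient of $\cos(n\varphi^{\pm1}(\vartheta))$ of index $n'>2N$ is $O((n')^{-j})$, for any fixed $j$. Since $\cos n'\vartheta$ is a polynomial of degree $n'$ in $x_3$, bounded by $1$, we obtain \eqref{local} with $K=2$.
\end{proof}

For each fixed $z$, the operators $T^{\pm1}$ and their adjoints act continuously on smooth functions of $(t,x)$. So \eqref{conj} also holds on $L^2(\T;h^0_\C)$, in the sense of distributions.

\section{The iterative scheme}\label{sec:iter}

In this section the hypotheses of Theorem \ref{abstract} hold, and $a>0$ is small. Constants do not depend on $a$ or on the step of the iteration.

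\subsection{The approximate solution}

\begin{lemma}\label{approx}
There are $z_a\in\mathcal T\cap\mathcal Z^+$ and linear maps $E_a:\K^+\to\mathcal T\cap\mathcal Z^+$, both polynomial in $a$, and an isomorphism $\B:\K^+\to\K^-$, such that $\Pi_\K E_a={\rm Id}$ and, in every norm,
\[
F_a(z_a)=O(a^{21}),\qquad F_a'(z_a)E_a=a^2\B+O(a^3),
\]
\[
z_a=ay_0+O(a^2),\qquad\overline m(z_a)=1+m_2(y_0)a^2+O(a^3).
\]
\end{lemma}

\begin{proof}
The map $F_a$ sends $\mathcal Z^+$ to $\mathcal Z^-$. By inverting $L_*$ order by order, we find polynomial maps $w_j:\K^+\to\mathcal T\cap\mathcal Z^+\cap\ker\Pi_\K$ and $\B_j:\K^+\to\K^-$ such that, as formal series,
\begin{equation}\label{formal}
F_a\Big(ay+\sum_{j\ge2}a^jw_j(y)\Big)=\sum_{j\ge3}a^j\B_j(y).
\end{equation}
The first term is $\B_3(y)=\varpi\om_*\pa_ty-\Pi_\K\big(d\X_2(y)w_2(y)+\X_3(y)\big)$. The operator $JL_*$ is symmetric, and $-J\om_*\pa_ty=\nabla H_2(y)$. Therefore
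\[
\pair{-J\B_3(y)}{\hat y}=d(\varpi I-Q)(y)\hat y,\qquad\hat y\in\K^+.
\]
This pairing between $\K^-$ and $\K^+$ is non-degenerate, because $I$ is positive definite. So $\B_3(y_0)=0$, and $\B:=d\B_3(y_0)$ is invertible.

Consequently there is a formal series $y(a)=y_0+ay_1+\cdots$ in $\K^+$ which cancels the right side of \eqref{formal}. Let $z_a$ be the truncation at order $20$ of $ay(a)+\sum a^jw_j(y(a))$. Let $E_a$ be the truncation at order $2$ of ${\rm Id}+\sum a^{j-1}dw_j(y(a))$. Differentiating \eqref{formal} in $y$ gives the formula for $F_a'(z_a)E_a$. The formula for $\overline m$ holds because $y_1$ has zero time average.
\end{proof}

\subsection{The linearized equation}
Put $\sigma:=2p+29$. For $z\in\mathcal Z^+$ write $L:=F_a'(z)$. We invert $L+\varsigma$, where $\varsigma>0$ is a small damping, under the condition
\begin{equation}\label{mel}
\varsigma+|\om(a)l-\bar\mu_k(z,\om(a))|\ge k^{-15}\qquad\text{for all }l\in\Z\text{ and all even }k\ge6.
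\end{equation}
For large $k$ this holds automatically, thanks to the damping.

\begin{proposition}\label{inverse}
Let $z\in\mathcal Z^+$ satisfy $\|z-z_a\|_{2\sigma+2}\le a^3$. Assume that \eqref{mel} holds with $0<\varsigma\le a$.

\noindent{\rm(i)} For every $f\in\mathcal Z^-$ there are $h\in\mathcal Z^+$ and $r\in\mathcal Z^-$ such that $Lh=f-\varsigma r$ and, for all integers $s\ge4$,
\begin{equation}\label{inv}
\|h\|_s+\|r\|_s\le C_sa^{-2}\big(\|f\|'_{s+\sigma}+\|z\|_{s+\sigma}\|f\|'_\sigma\big).
\end{equation}
{\rm(ii)} For every $h\in\mathcal Z^+$,
\begin{equation}\label{apriori}
\|h\|_\sigma\le Ca^{-2}\big(\|Lh\|'_{2\sigma}+\varsigma\|h\|_{2\sigma}\big).
\end{equation}
\end{proposition}

\begin{proof}
For $c=c^++c^-\in\K$ put $\mathcal Ec:=c^++a^{-2}LE_a\B^{-1}c^-$. By Lemmas \ref{tame} and \ref{approx},
\begin{equation}\label{border}
|\mathcal Ec-c|_{20}\le Ca|c|,\qquad\|\mathcal Ec\|'_s\le C_sa^{-2}(1+\|z\|_{s+2})|c|.
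\end{equation}
We claim that for $f\in\mathcal Z$ the problem
\begin{equation}\label{bordered}
(L+\varsigma)w+\mathcal Ec=f,\qquad\Pi_\K w=0
\end{equation}
has a unique solution $(w,c)\in\mathcal Z\times\K$, and that $\|w\|_s+a^{-2}|c|$ is bounded by the right side of \eqref{inv}.

The claim implies (i): take the $\mathcal Z^-$ part of \eqref{bordered}, and set $h=w^++a^{-2}E_a\B^{-1}c^-$ and $r=w^-$. It also implies (ii). Indeed, given $h$, the pair $w=h-E_a\Pi_\K h$, $c=a^2\B\Pi_\K h$ solves \eqref{bordered} with $f=Lh+\varsigma w$.

\smallskip\noindent
{\bf Step 1: low norms.} Write $\om=\om(a)$. Let $L_0$ be the diagonal operator that acts on the coefficient of $P_k$ as
\[
\om(\pa_t-\ii)\ \ (k=2),\qquad\om(\pa_t-3\ii)\ \ (k=4),\qquad\om\pa_t-\ii\mu_k(t)+\varsigma\ \ (k\ge6).
\]
For $k\ge6$, the periodic phase $\exp(\ii\om^{-1}\int_0^t(\mu_k-\bar\mu_k))$ conjugates this operator to $\om\pa_t-\ii\bar\mu_k+\varsigma$. By \eqref{mel}, its inverse on $L^2(\T)$ has norm at most $2k^{15}$. For $k=2,4$, the kernel and the cokernel of $L_0$ are $T_0^{-1}\K$. Hence
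\[
\mathbb L_0(v,c):=(L_0v+T_0^{-1}c,\ \Pi_\K T_0v)
\]
has an inverse that is uniformly bounded from $L^2(\T;h_\C^{s+15})\times\K$ to $L^2(\T;h_\C^s)\times\K$.

Put $w=Tv$. By \eqref{conj}, problem \eqref{bordered} reads $(\mathbb L_0+\mathbb L_1)(v,c)=(T^{-1}f,0)$. The operator $\mathbb L_1$ collects $-Rv$, the corrections to the entries $k=2,4$, the term $T^{-1}\mathcal Ec-T_0^{-1}c$, and $\Pi_\K(T-T_0)v$. By Proposition \ref{regu}(ii) and \eqref{border}, it has norm $O(a)$ from $L^2(\T;h_\C^0)\times\K$ to $L^2(\T;h_\C^{20})\times\K$. A Neumann series gives a unique solution with $w\in L^2(\T;X^0)$, and
\begin{equation}\label{low}
|w|_4+|c|\le C|f|_{19}.
\end{equation}

\smallskip\noindent
{\bf Step 2: space derivatives.} Let $w'\in L^2(\T;X^4)$, $f'=(L+\varsigma)w'$, $v'=T^{-1}w'$ and $N\ge4$. On the modes $k\ge6$ we have $L_0v'=T^{-1}f'+Rv'$. We use \eqref{local} for $T$, then the bounds on $L_0^{-1}$ and $R$, then \eqref{local} for $T^{-1}$:
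\begin{equation}\label{tail}
\begin{aligned}
|\Pi_{>K^2N}w'|_4&\le C|\Pi_{>KN}v'|_4+CN^{-1}|w'|_0\\
&\le C|\Pi_{>KN}T^{-1}f'|_{19}+CN^{-1}|w'|_0\\
&\le C|\Pi_{>N}f'|_{19}+CN^{-1}\big(|f'|_0+|w'|_0\big).
\end{aligned}
\end{equation}

We apply this, with $4N$ in place of $N$, to the tail $w'=\Pi_{>2N}w$. With $\A=\X'(z)$ and $\tilde f=f-\mathcal Ec$, we have
\[
f'=\Pi_{>2N}\tilde f+\Pi_{>2N}\A\Pi_{\le2N}w-\Pi_{\le2N}\A\Pi_{>2N}w.
\]
Put $\theta(N):=|\Pi_{>N}w|_4$. Then
\[
\Pi_{>4N}f'=\Pi_{>4N}\tilde f+\Pi_{>4N}\A\Pi_{\le2N}w,
\]
\[
|f'|_0\le|\Pi_{>2N}\tilde f|_0+|\Pi_{>2N}\A\Pi_{\le N}w|_0+C\theta(N).
\]
Let $\Xi_s:=a^{-2}\big(\|f\|'_s+(1+\|z\|_s)\|f\|'_\sigma\big)$. From \eqref{offdiag}, \eqref{border}, \eqref{low} and \eqref{tail} we obtain, for every integer $s\ge0$ and all $N\ge1$,
\[
\theta(4K^2N)\le CN^{-1}\theta(N)+C_sN^{-s}\,\Xi_{s+25}.
\]
Starting from \eqref{low}, induction on $s$ gives $\sup_{N\ge1}N^s\theta(N)\le C_s\Xi_{s+25}$. Summing over dyadic $N$ yields $|w|_s\le C_s\Xi_{s+25}$.

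\smallskip\noindent
{\bf Step 3: time derivatives.} We have $\om\pa_tw=\A w-\varsigma w+\tilde f$, so $w\in\mathcal Z$. For $0\le j<p$ and $s\ge4$, Lemma \ref{tame} gives
\[
\|w\|_{H^{j+1}(\T;X^s)}\le C_s\big(\|w\|_{H^j(\T;X^{s+2})}+\|z\|_{s+2}\|w\|_{H^j(\T;X^4)}+\|\tilde f\|'_s\big).
\]
Since $\|z\|_\sigma\le1$, we have $\Xi_{29+2j}\le Ca^{-2}\|f\|'_\sigma$. Induction on $j$ then gives $\|w\|_{H^j(\T;X^s)}\le C_s\Xi_{s+25+2j}$. The case $j=p$, together with \eqref{low}, proves the claim.
\end{proof}

\subsection{The iterative Lemma}
Set
\[
d:=\sigma+2,\qquad\delta_n:=a^{20(3/2)^n},\qquad N_n:=\delta_n^{-1/(4d)},\qquad z^0:=z_a.
\]
Suppose that $z^n$ is defined. If \eqref{mel} fails for $(z,\varsigma)=(z^n,\delta_n)$, we stop. Otherwise we apply Proposition \ref{inverse}(i) with $f=F_a(z^n)$ and put $z^{n+1}:=z^n-\Pi_{\le N_n}h$.

\begin{lemma}[Iterative Lemma]\label{iter}
For $a$ small, every iterate that is defined belongs to $\mathcal Z^+$ and satisfies
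\begin{equation}\label{ind}
\|F_a(z^n)\|'_{2\sigma}\le\delta_n,\qquad\|z^n\|_{15d}\le\delta_n^{-1},\qquad\|z^n-z_a\|_{2\sigma+2}\le a^{12}.
\end{equation}
Moreover, for $s\ge15d$,
\begin{equation}\label{incr}
\|z^{n+1}-z^n\|_\sigma\le Ca^{-2}\delta_n,\qquad\|z^{n+1}\|_s\le C_sa^{-2}\delta_n^{-1/4}\|z^n\|_s.
\end{equation}
\end{lemma}

\begin{proof}
For $n=0$, \eqref{ind} follows from Lemma \ref{approx}. Assume it up to $n$. By \eqref{inv} and \eqref{eq:tame},
\[
\|h\|_\sigma+\|r\|_\sigma\le Ca^{-2}\delta_n,\qquad\|h\|_{s-d}+\|r\|_{s-d}\le C_sa^{-2}\|z^n\|_s.
\]
This gives \eqref{incr}, because $N_n^d=\delta_n^{-1/4}$. For $u=h$ and $u=r$ it also gives
\[
\begin{aligned}
\|\Pi_{\le N_n}u\|_{2\sigma+2}&\le Ca^{-2}\delta_n^{3/4},\\
\|\Pi_{>N_n}u\|_{2\sigma+2}&\le N_n^{-12d}\|u\|_{14d}\le Ca^{-2}\delta_n^2.
\end{aligned}
\]
Summing the first bound over the steps, we get $\|z^{n+1}-z_a\|_{2\sigma+2}\le Ca^{13}\le a^{12}$.

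By Taylor's formula, $F_a(z^{n+1})$ is the sum of $\delta_nr+L\Pi_{>N_n}h$ and a quadratic remainder. By \eqref{eq:tame}, the norm $\|\cdot\|'_{2\sigma}$ of the remainder is at most $C\|\Pi_{\le N_n}h\|_{2\sigma+2}\|h\|_4$. Hence
\[
\|F_a(z^{n+1})\|'_{2\sigma}\le Ca^{-4}\delta_n^{7/4},\qquad\|z^{n+1}\|_{15d}\le Ca^{-2}\delta_n^{-5/4}.
\]
Since $\delta_n^{1/4}\le a^5$ and $\delta_{n+1}=\delta_n^{3/2}$, this proves \eqref{ind} at step $n+1$.
\end{proof}

\subsection{Control of the small divisors}

\begin{lemma}\label{measure}
For $\e$ small, the values $a\in[\e,2\e]$ for which the iteration stops are covered by countably many intervals of total length at most $C\e^2$.
\end{lemma}

\begin{proof}
{\bf Step 1: transversality.} Define
\[
\rho_k(a,v):=\frac{\om_*}{\om(a)}\,\frac{\bar\mu_k(z_a+v,\om(a))}{\Omega_k}.
\]
We have $\rho_k(0,0)=1$. We also have $\pa_a\rho_k(0,0)=0$, because $y_0(t+\pi)=-y_0(t)$ and $\bar\mu_k$ is invariant under translations. By Proposition \ref{regu}(iii) and Lemma \ref{approx}, $\rho_k$ is Lipschitz in $v$ for $\|\cdot\|_p$, uniformly in $k$, and
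\begin{equation}\label{twist}
\pa_a\rho_k(a,v)=2\big(m_2(y_0)-\varpi\big)a+O\big(ak^{-1/2}+a^2+\|v\|_p\big).
\end{equation}

Let $\mathcal R_{k,l}$ be the set of $a\in[\e,2\e]$ for which the iteration stops, at some step $n$, because \eqref{mel} fails for the pair $(k,l)$. For such an $a$, with $v=z^n-z_a$,
\begin{equation}\label{bad}
\delta_n<k^{-15},\qquad|\om_*l-\Omega_k\rho_k(a,v)|\le2k^{-15}.
\end{equation}
By Lemma \ref{arith}, $8l^2-\Omega_k^2$ is a nonzero integer. Hence $|\om_*l-\Omega_k|\ge\frac14k^{-3/2}$. Since $\rho_k(a,v)=1+O(\e^2)$, the set $\mathcal R_{k,l}$ is empty unless
\begin{equation}\label{range}
k\ge C^{-1}\e^{-2/3},\qquad|l|\le Ck^{3/2}.
\end{equation}

\smallskip\noindent
{\bf Step 2: comparison of two parameters.} Let $a,a'\in\mathcal R_{k,l}$, with stopping steps $n\ge n'$ and corrections $v,v'$. We claim that
\begin{equation}\label{lip}
\|v-v'\|_\sigma\le C\big(\e^{-2}k^{-10}+\e^{10}|a-a'|\big).
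\end{equation}
If $n=0$, then $v=v'=0$. Otherwise let $\tilde v=z^{n-1}-z_a$ be the previous correction for the parameter $a$. Condition \eqref{mel} holds at that step, and $\delta_{n-1}=\delta_n^{2/3}<k^{-10}$.

Put $\tilde F(a,v):=F_a(z_a+v)$. The function $a\mapsto\tilde F(a,0)$ is smooth and vanishes to order $21$ at $0$. Together with \eqref{eq:tame} and \eqref{ind}, this gives $\|\pa_a\tilde F(\cdot,v')\|'_{2\sigma}\le C\e^{12}$ on $[\e,2\e]$. Therefore
\[
\|\tilde F(a,v')\|'_{2\sigma}+\|\tilde F(a,\tilde v)\|'_{2\sigma}\le2k^{-10}+C\e^{12}|a-a'|.
\]
Let $h=v'-\tilde v$ and $L=F_a'(z^{n-1})$. Taylor's formula and \eqref{eq:tame} give
\[
\|Lh\|'_{2\sigma}\le2k^{-10}+C\e^{12}|a-a'|+C\e^{12}\|h\|_4.
\]
We insert this in \eqref{apriori}, with $\varsigma=\delta_{n-1}$, and absorb the last term. Since $\|v-\tilde v\|_\sigma\le C\e^{-2}k^{-10}$ by \eqref{incr}, we obtain \eqref{lip}.

\smallskip\noindent
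{\bf Step 3: summation.} Recall that $m_2(y_0)\ne\varpi$. By \eqref{twist}, \eqref{range} and \eqref{bad},
\[
C^{-1}\e|a-a'|\le|\rho_k(a,v')-\rho_k(a',v')|\le4k^{-15}+C\|v-v'\|_\sigma.
\]
With \eqref{lip}, this shows that $\mathcal R_{k,l}$ has diameter at most $C\e^{-3}k^{-10}$. The sum of the diameters is at most
\[
C\e^{-3}\sum_{k\ge C^{-1}\e^{-2/3}}k^{-17/2}\le C\e^2.\qedhere
\]
\end{proof}

\subsection{Convergence and proof of Theorem \ref{abstract}}

\begin{proof}[{\bf Proof of Theorem \ref{abstract}}]
Fix $a_0$ small. Let $\mathcal G$ be the complement in $(0,a_0]$ of the intervals given by Lemma \ref{measure} for $\e=2^{-j}a_0$, $j\ge1$. Then \eqref{meas} holds, and for $a\in\mathcal G$ all the iterates are defined.

Since $a^{-2}\le\delta_n^{-1/10}$, \eqref{incr} gives
\[
\|z^{n+1}-z^n\|_\sigma\le C\delta_n^{9/10},\qquad\delta_{n+1}\|z^{n+1}\|_s\le C_s\delta_n^{3/20}\,\delta_n\|z^n\|_s.
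\]
The second bound implies $\|z^n\|_s\le C_s\delta_n^{-1}$ for every $s$. Interpolating with the first, we get $\|z^{n+1}-z^n\|_s\le C_s\delta_n^{1/2}$ for every $s$.

Hence $z^n$ converges in all the norms $\|\cdot\|_s$ to a limit $z$, with $\|z-z_a\|_s\le C_sa^{10}$. By \eqref{ind}, $F_a(z)=0$. Differentiating this equation in $t$ shows that $z\in\mathcal Z^+$, and that $z=ay_0+O(a^2)$ in every $C^r$ norm.
\end{proof}

\appendix
\section{Technical Lemmata}

The first lemma collects standard properties of the Dirichlet--Neumann operator; compare \cite{La,BJL} and \cite[Chapter 7]{Ta}.

\begin{lemma}\label{DN}
{\rm(i)} The map $q\mapsto G(q)$ is analytic from a neighborhood of $0$ in $H^{15/4}$ to $\mathcal L(H^{15/4},H^{11/4})$.

\noindent{\rm(ii)} For smooth $q$, $G(q)$ is a classical operator of order $1$ with principal symbol $\mathtt j|\xi|_g$. It depends smoothly on $q\in C^\infty$.

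\noindent{\rm(iii)} One has
\begin{equation}\label{shape}
dG(q)[\hat q]\psi=-G(q)\big(e^{-3\eta}\mathtt b\,\hat q\big)-\dv\big(e^{-2\eta}(\nabla\psi-\mathtt b\nabla\eta)\hat q\big).
\end{equation}
\end{lemma}

\begin{proof}
(i) Extend $\varrho$ harmonically to the unit ball, and pull back the Laplace equation by $x\mapsto\varrho(x)x$. We obtain an equation in divergence form. Its coefficients depend analytically on $q$ in the algebra $H^{13/4}$ of the ball, and they form the identity matrix for $q=0$. A Neumann series solves the Dirichlet problem in $H^{17/4}$, and $G(q)\psi$ is the conormal derivative of the solution.

(ii) Green's formula reads $\mathsf S(q)G(q)=\frac12+\mathsf K(q)$. Here $\mathsf K$ is the double layer operator, and $\mathsf S$ has the kernel $(4\pi|\varrho(x)x-\varrho(x')x'|)^{-1}$ with respect to the area of $\Sp$. Both are classical of order $-1$, and their explicit kernels show that they depend smoothly on $q$. The operator $\mathsf S$ is invertible and elliptic, with principal symbol $(2\mathtt j|\xi|_g)^{-1}$. The parametrix construction shows that its inverse is classical and smooth in $q$.

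(iii) Let $\Phi$ be harmonic near the closed drop, and let $y=\log r$. Then $\pa_y(e^y\pa_y\Phi)=-e^y\Delta\Phi$ and $G(q)\psi=e^y(\pa_y\Phi-\nabla\eta\cdot\nabla\Phi)|_{y=\eta}$. Vary $\eta$ by $\hat\eta=e^{-3\eta}\hat q$, keeping $\Phi$ fixed. The trace $\psi$ varies by $\mathtt b\hat\eta$, and $G(q)\psi$ varies by $-\dv(e^\eta(\nabla\psi-\mathtt b\nabla\eta)\hat\eta)$. This is \eqref{shape} for such traces. They are dense in $C^\infty$, because the drop is star-shaped.
\end{proof}

The second lemma determines the exact resonances. We use the following theorem of Rickert \cite{Ri}: for all positive integers $p_1,p_2,u$,
\begin{equation}\label{rickert}
\max\Big\{\Big|\sqrt2-\frac{p_1}u\Big|,\ \Big|\sqrt3-\frac{p_2}u\Big|\Big\}>10^{-7}u^{-1.913}.
\end{equation}

\begin{lemma}\label{arith}
If $k\ge2$ is even and $\Omega_k^2=8l^2$ for an integer $l$, then $k=2$ or $k=4$.
\end{lemma}

\begin{proof}
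With $k=2j$ the equation reads $j(j+1)(2j-1)=2l^2$. The three factors are pairwise coprime, except that $\gcd(j+1,2j-1)$ may be $3$. So $2j-1$ equals $u^2$ or $3u^2$, with $u$ odd.

If $2j-1=u^2$, then $j$ is odd and $j+1=2w^2$. Thus $4w^2-u^2=3$, which forces $u=1$ and $k=2$.

If $2j-1=3u^2$, then $j\equiv2\pmod4$. So $j=2v^2$ and $j+1=3w^2$, and
\[
4v^2-3u^2=1,\qquad4w^2-2u^2=2,\qquad3w^2-2v^2=1.
\]
The first two equations give $|\sqrt3-2v/u|<u^{-2}$ and $|\sqrt2-2w/u|<u^{-2}$. By \eqref{rickert}, $v\le u<10^{81}$.

The third is a Pell equation, whose positive solutions are $w\sqrt3+v\sqrt2=(\sqrt3+\sqrt2)(5+2\sqrt6)^n$, $n\ge0$. So $v=v_n$, where
\[
v_0=1,\qquad v_1=11,\qquad v_{n+1}=10v_n-v_{n-1}.
\]
Since $v_n\ge9^n$, we have $n\le84$.

Next, $(2v-1)(2v+1)=3u^2$, and the two factors are coprime. Since $2$ is not a square modulo $3$, it follows that $2v-1$ and $3(2v+1)$ are squares. We now reduce the sequence $v_n$ modulo five primes.
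\begin{itemize}
\item Modulo $3$, $v_n\equiv(-1)^n$. As $3\mid2v+1$, $n$ is even.
\item Modulo $5$, the sequence repeats $1,1,4,4$. As $2\cdot4-1$ is not a square, $4\mid n$.
\item Modulo $11$, it repeats $1,0,-1$. As $-1$ and $-3$ are not squares, $12\mid n$.
\item Modulo $17$, it has period $18$, with $v_6\equiv7$ and $v_{12}\equiv9$. These give $3(2v+1)\equiv11$ and $6$, which are not squares. So $36\mid n$.
\item Modulo $13$, it has period $7$, so $v_{36}\equiv11$ and $v_{72}\equiv5$. Then $2v_{36}-1\equiv8$ and $3(2v_{72}+1)\equiv7$, which are not squares.
\end{itemize}
Hence $n=0$, $v=1$ and $k=4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} T. Alazard, P. Baldi, \emph{Gravity capillary standing water waves}, Arch. Ration. Mech. Anal. 217 (2015).

\bibitem{BBHM} P. Baldi, M. Berti, E. Haus, R. Montalto, \emph{Time quasi-periodic gravity water waves in finite depth}, Invent. Math. 214 (2018).

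\bibitem{BJL} P. Baldi, V. Julin, D. A. La Manna, \emph{Liquid drop with capillarity and rotating traveling waves}, arXiv preprint (2024).

\bibitem{BLL} P. Baldi, D. A. La Manna, G. La Scala, \emph{Bifurcation from multiple eigenvalues of rotating traveling waves on a capillary liquid drop}, arXiv preprint (2025).

\bibitem{BGMR} D. Bambusi, B. Gr\'ebert, A. Maspero, D. Robert, \emph{Growth of Sobolev norms for abstract linear Schr\"odinger equations}, J. Eur. Math. Soc. 23 (2021).

\bibitem{BB} M. Berti, P. Bolle, \emph{Sobolev quasi-periodic solutions of multidimensional wave equations with a multiplicative potential}, Nonlinearity 25 (2012).

\bibitem{BM} M. Berti, R. Montalto, \emph{Quasi-periodic standing wave solutions of gravity-capillary water waves}, Mem. Amer. Math. Soc. 263 (2020).

\bibitem{BP} M. Berti, M. Procesi, \emph{Nonlinear wave and Schr\"odinger equations on compact Lie groups and homogeneous spaces}, Duke Math. J. 159 (2011).

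\bibitem{BG} K. Beyer, M. G\"unther, \emph{On the Cauchy problem for a capillary drop. I. Irrotational motion}, Math. Methods Appl. Sci. 21 (1998).

\bibitem{CW} W. Craig, C. E. Wayne, \emph{Newton's method and periodic solutions of nonlinear wave equations}, Comm. Pure Appl. Math. 46 (1993).

\bibitem{FG} R. Feola, B. Gr\'ebert, \emph{Reducibility of Schr\"odinger equation on the sphere}, arXiv preprint (May 2019).

\bibitem{FGN} R. Feola, B. Gr\'ebert, T. Nguyen, \emph{Reducibility of Schr\"odinger equation on a Zoll manifold with unbounded potential}, arXiv:1910.10657.

\bibitem{Ha} R. S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. 7 (1982).

\bibitem{IPT} G. Iooss, P. I. Plotnikov, J. F. Toland, \emph{Standing waves on an infinitely deep perfect fluid under gravity}, Arch. Ration. Mech. Anal. 177 (2005).

\bibitem{La} D. Lannes, \emph{The water waves problem}, Amer. Math. Soc., 2013.

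\bibitem{NB} R. Natarajan, R. A. Brown, \emph{Third-order resonance effects and the nonlinear stability of drop oscillations}, J. Fluid Mech. 183 (1987).

\bibitem{PT} P. I. Plotnikov, J. F. Toland, \emph{Nash--Moser theory for standing water waves}, Arch. Ration. Mech. Anal. 159 (2001).

\bibitem{Ra} Lord Rayleigh, \emph{On the capillary phenomena of jets}, Proc. Roy. Soc. London 29 (1879).

\bibitem{Ri} J. H. Rickert, \emph{Simultaneous rational approximations and related Diophantine equations}, Math. Proc. Cambridge Philos. Soc. 113 (1993), 461--472.

\bibitem{Sh} C. Shao, \emph{Longtime dynamics of irrotational spherical water drops: initial notes}, arXiv preprint (2023).

\bibitem{Ta} M. E. Taylor, \emph{Partial differential equations II}, Springer, 1996.

\bibitem{TB} J. A. Tsamopoulos, R. A. Brown, \emph{Nonlinear oscillations of inviscid drops and bubbles}, J. Fluid Mech. 127 (1983).

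\bibitem{We} A. Weinstein, \emph{Asymptotics of eigenvalue clusters for the Laplacian plus a potential}, Duke Math. J. 44 (1977).

\end{thebibliography}

\end{document}
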